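\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[body={16cm,22cm},centering]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}

\title[Curvature estimates in cohesive zone models]{Curvature Estimates and Universality of the Crack Front\\ in Cohesive Zone Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study stable equilibria of Barenblatt's cohesive energy for a planar crack in a three-dimensional body that is large compared with the cohesive length. If the load has one sign and stays below the strength of the material, or has any sign and is of Griffith size, we show that the free boundary has no degenerate points and is $C^{2,\alpha}$, with estimates independent of the cohesive length. Near each of its points the solution agrees, up to a quantified error, with one profile determined by the material. This proves Barenblatt's two hypotheses for this model.
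\end{abstract}

\maketitle

\section{Introduction}

Barenblatt's theory of fracture \cite{Bar} removes the infinite stresses of Griffith's theory by means of cohesive forces between the lips of the crack. It rests on two hypotheses. The first is that these forces act in a narrow band along the edge of the crack. The second, known as \emph{autonomy}, is that in this band the normal section of the crack does not depend on the loads. They are the basis of the classical comparison between the two theories \cite{Wil}. The brittle limit has also been studied by variational methods (see for instance \cite{Gia}), but these do not resolve the edge. To our knowledge, the two hypotheses have not been derived from the model in three dimensions, where the shape of the edge is unknown.

In this paper we derive them in the setting of Caffarelli, Cagnetti, and Figalli \cite{CCF}. The body is the strip $\R^n\times(-A,A)$, with points $z=(x,y)$. The displacement is scalar, cracks lie on $\{y=0\}$, and the energy is
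\[
\frac12\int_{\{0<|y|<A\}}|\nabla \mathrm v|^2\,dz+\int_{\R^n}g(|[\mathrm v]|)\,dx,
\]
where $[\mathrm v]$ is the jump of $\mathrm v$. The even part of a critical point is harmonic. The odd part $u$ takes a given value $u_A$ on $\{y=A\}$ and solves
\begin{equation}\label{eq}
\begin{cases}
\Delta u=0&\text{in }\{y>0\},\\
|\partial_yu|\le g'(0)&\text{on }\{y=0\},\\
\partial_yu=g'(2|u|)\operatorname{sgn}u&\text{on }K_u:=\{y=0,\ u\ne0\}.
\end{cases}
\end{equation}
The set $K_u$ is the crack, its boundary $\partial K_u$ in $\R^n$ is the free boundary, or \emph{front}, and $g'(0)$ is the strength of the material.

It is proved in \cite{CCF} that $u\in C^{1,1/2}$, and that $\partial K_u$ is $C^{1,\alpha}$ near the non-degenerate points, where $u-g'(0)y$ decays more slowly than quadratically. The other points are not treated. Moreover, \cite{CCF} requires $2A\|g''\|_{L^\infty}<1$. This means that the body is thinner than the cohesive length $1/\|g''\|_{L^\infty}$, and it makes the energy convex. Barenblatt's hypotheses concern the opposite regime $A\to\infty$, in which convexity and uniqueness are lost.

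We assume throughout that
\begin{equation}\label{g}
g\in C^3[0,\infty)\text{ is concave and bounded},\quad g(0)=0<g'(0),\quad \sup_{t\ge0}\,(1+t)^3|g'''(t)|<\infty .
\end{equation}
Examples are $1-e^{-t}$, $t/(1+t)$, and all smooth concave laws that are eventually constant. Replacing $u$ by $u/k$ and $g(t)$ by $k^{-2}g(kt)$, we normalize $\sup g=\pi/4$. A solution is \emph{stable} if
\begin{equation}\label{stable}
Q(\xi,\xi):=\int_{\{y>0\}}|\nabla\xi|^2\,dz+2\int_{\{y=0\}}g''(2|u|)\,\xi^2\,dx\ge0
\end{equation}
for every Lipschitz $\xi$ with compact support in the union of the domain and $K_u$. Every local minimizer is stable.

A \emph{profile} is a solution $U(s,y)$ of \eqref{eq} in the upper half-plane such that
\[
0\le U\le C(1+|s|+y)^{1/2}\text{ for some }C,\qquad \partial_sU\ge0,\qquad K_U=(0,\infty).
\]
We show in Proposition~\ref{profile} that there is exactly one. Writing $x=(x',x_n)$, our main result is the following.

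\begin{theorem}\label{main}
Let $n=2$, $\alpha\in(0,1)$, $0<\sigma<g'(0)$, and $M>0$. There are $A_0$ and $C$, depending only on $g,\alpha,\sigma,M$, with the following property. Let $A\ge A_0$, and let $u\in C(\R^n\times[0,A])$ be a bounded stable solution of \eqref{eq} with
\begin{equation}\label{load}
\text{either}\quad 0\le u_A\le\sigma A\qquad\text{or}\quad|u_A|\le M\sqrt A .
\end{equation}
Let $x_0$ be any point of $\partial K_u$. Then, after a rigid motion of $\R^n$ taking $x_0$ to the origin and possibly a change of sign of $u$:
\begin{itemize}
\item[(i)] in $\{|x|<A/C\}$ we have $K_u=\{x_n>\gamma(x')\}$, where $\gamma(0)=0$, $\nabla\gamma(0)=0$, and
\[
A\,\|D^2\gamma\|_{L^\infty}+A^{1+\alpha}[D^2\gamma]_{C^{0,\alpha}}\le C;
\]
\item[(ii)] $|u(s\e_n,y)-U(s,y)|\le CA^{-\alpha}(1+|s|+y)^{\frac12+\alpha}$ whenever $|s|+y\le A/C$;
\item[(iii)] $\sup_{\{|z|<r,\,y>0\}}|u-g'(0)y|=r^{3/2+o(1)}$ as $r\to0$, so $x_0$ is non-degenerate.
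\end{itemize}
\end{theorem}

If the body is rescaled to unit thickness, (i) is a $C^{2,\alpha}$ bound for the whole front, independent of the cohesive length. Statement (ii) is autonomy, with a rate. Since $U(s,0)\sim\sqrt s$, it also shows that any given opening is reached within a bounded distance from the front, which is the first hypothesis. The first alternative in \eqref{load} is natural: under a uniform load, the uncracked state is an equilibrium exactly when $|u_A|\le g'(0)A$. In the second one, the elastic energy is at most of the order of the fracture energy. Concavity is not assumed in \cite{CCF}, and it is essential to our method.

The main difficulty is that \eqref{eq} contains two different free boundary problems. At small scales it is a Signorini problem, with homogeneity $3/2$. At large scales it resembles the thin one-phase problem of \cite{CRS}, whose model solution is Griffith's crack
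\[
U_0(z):=\operatorname{Re}\sqrt{x_n+iy}.
\]
For that limit problem, flat free boundaries are $C^{2,\alpha}$ \cite{DR,DS}, minimizers are regular when $n=2$ \cite{DS2}, and stable cones are flat when $n=2$ \cite{FR}. These facts do not exclude microcracks or small unbroken ligaments for finite $A$. For the related approximation of combustion type, uniform H\"older bounds and the passage to the limit are in \cite{PSS}. For local equations, uniform estimates on interfaces are due to Audrito and Serra \cite{AS} (first order, one-phase problems) and to Wang and Wei \cite{WW} (second order, Allen--Cahn). See also \cite{FS} for curvature estimates in the stable Bernoulli problem.

We pass from one scale to the other through our second result, which needs no stability and holds in every dimension.

\begin{theorem}\label{flat}
Let $n\ge2$ and $\alpha\in(0,1)$. There are $\delta,R_0,C>0$, depending only on $n,g,\alpha$, with the following property. If $R\ge R_0$, $u$ solves \eqref{eq} in the half-ball $B_R^+$, $0\in\partial K_u$, and $|u-U_0|\le\delta\sqrt R$ in $B_R^+$, then after a rotation {\rm(i)--(iii)} hold with $R$ in place of $A$.
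\end{theorem}

Concavity of $g$ makes Kelvin transforms of solutions into subsolutions. A local form of the method of moving spheres \cite{LZ} then shows that flat fronts are Lipschitz, at all scales at once. The Kelvin transform was used to this end for minimizers of interior semilinear problems in \cite{AKS} (see also the references there). We then prove a Schauder estimate for $\partial_iu/\partial_nu$ by compactness. Infinitesimal rotations of $u$ serve as exact correctors, in the spirit of \cite{AL}, and the limit equation is the one of \cite{DR}. Stability enters only through a logarithmic cut-off, as in \cite{CSM,CSV}.

Section 2 fixes the notation, and Section 3 contains estimates valid for all solutions. Lipschitz and curvature estimates are proved in Sections 4 and 5. In Section 6 we study the profile and prove Theorem~\ref{flat}. Section 7 contains the proof of Theorem~\ref{main}.

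\section{Notation}

We identify $\R^n$ with $\{y=0\}$. We write $B_r(z)$ for balls of $\R^{n+1}$, $B_r^+=B_r\cap\{y>0\}$, $B_r^n=B_r\cap\R^n$, $\nabla'$ for the gradient in $x'$, and $h^\pm=\max\{\pm h,0\}$. Unless otherwise stated, functions are extended evenly in $y$, and on $\R^n$ the derivative $\partial_y$ is taken from above. With $x_n+iy=\rho e^{i\phi}$, we set $\Gamma_0=\{\rho=0\}$, $\Lambda_0=\{y=0,\,x_n\le0\}$, and
\[
U_0=\rho^{1/2}\cos\tfrac\phi2,\qquad W=\partial_nU_0=\frac{U_0}{2\rho},\qquad U_1=\tfrac23\rho^{3/2}\cos\tfrac{3\phi}2 .
\]
Note that $|U_1|\le2\rho U_0$, and that $U_0\ge y/2$ in $B_1^+$.

Let $F(t)=g(2t)/2$ and $f=F'$. Then $f\ge0\ge f'$ and $tf(t)\le F(t)\le\pi/8$. As $t\to\infty$ we have $tf(t)\le2F(t)-2F(t/2)\to0$, and interpolation with \eqref{g} gives $t^2f'(t)\to0$. If $u$ is a solution, then
\[
u_{x_0,r}(z):=r^{-1/2}u(x_0+rz)
\]
solves \eqref{eq} with $F_r(t)=F(\sqrt r\,t)$ and $f_r=F_r'$ in place of $F$ and $f$. We call such a function an \emph{$r$-solution}. As $r\to\infty$, $f_r\to0$ in $C^1[t,\infty)$ for every $t>0$.

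Solutions are understood to be locally $H^1$ up to $\R^n$. By the theory of the Neumann problem, they are locally $C^{0,\beta}$ for all $\beta<1$, they are $C^2$ up to $K_u$, and $\nabla u(\cdot,y)\to\nabla u(\cdot,0)$ in $L^2_{loc}$. The functions $u^\pm$ are subharmonic where they are positive, hence everywhere. In particular,
\begin{equation}\label{cacc}
\int_{B_{3r/4}}|\nabla u|^2\le Cr^{n-1}\sup_{B_r}u^2 .
\end{equation}

Let $\Lambda_u=\{y=0,\,u=0\}$, and let $\cV$ be the $H^1$ closure of the test functions in \eqref{stable}. It is a lattice, and contains all compactly supported continuous $H^1$ functions that vanish on $\Lambda_u$. We call $h$ \emph{admissible} if it is harmonic in $\{y>0\}$, $C^1$ up to $K_u$, and $\zeta h\in\cV$ for all cut-off functions $\zeta$. We then set
\[
\cB h:=\partial_yh-f'(|u|)h\quad\text{on }K_u .
\]
If $\cB h$ is bounded, then $Q(h,\xi)=-\int_{K_u}\xi\,\cB h$ for compactly supported $\xi\in\cV$. A \emph{Jacobi field} is an admissible $h$ with $\cB h=0$. It satisfies
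\begin{equation}\label{jac}
Q(\zeta h,\zeta h)=\int_{\{y>0\}} h^2|\nabla\zeta|^2 .
\end{equation}

Besides textbook elliptic estimates, we use the following two results.

\smallskip\noindent
\textbf{(ACF)} \cite{ACF}, \cite[Chapter 2]{PSU}. If $v$ is continuous, $v(0)=0$, and $v^\pm$ are subharmonic, then
\[
\Phi_v(r)=r^{-4}\int_{B_r}\frac{|\nabla v^+|^2}{|z|^{n-1}}\int_{B_r}\frac{|\nabla v^-|^2}{|z|^{n-1}}
\]
is nondecreasing, and each integral is at most $C\sup_{B_{2r}}v^2$. If $\Phi_v$ is constant, then either $v$ has one sign or $v=k_+(z\cdot e)^+-k_-(z\cdot e)^-$ with $k_\pm>0$.

\smallskip\noindent
\textbf{(DG)} De Giorgi's estimate for mixed problems \cite{Sta}. If $\Lambda_u$ is the subgraph of a $1$-Lipschitz function, $h$ is admissible in $B_1$, and $|\partial_yh|\le a|h|+b$ on $K_u$, then $\|h\|_{C^{0,\beta}(B_{1/2})}\le C(\|h\|_{L^1(B_1)}+b)$, with $\beta,C>0$ depending only on $n$ and $a$.

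\section{Basic properties of solutions}

We begin with two comparison tools. The first is a variant of \cite[Lemma 7.2]{CCF}.

\begin{lemma}\label{barrier}
Let $\lambda>0$ and $c_n=1/(4n+4)$. Let $h\in C(\overline{B_r^+})$ be harmonic in $B_r^+$, with $\partial_yh\le\lambda/2$ on $B_r^n\cap\{h<0\}$. If $h\ge\lambda(y-c_nr)$ in $B_r^+$, then $h\ge\lambda y/2$ in $B_{r/2}^+$.
\end{lemma}

\begin{proof}
We may take $r=\lambda=1$. For $\bar x\in B^n_{1/2}$, the function
\[
h-\frac y2+\frac{|x-\bar x|^2-ny^2}{n+1}
\]
is harmonic in $B_{1/2}^+(\bar x)$, and is at least $y/2-y^2\ge0$ on the curved boundary. By Hopf's lemma it has no negative minimum on the flat boundary. So it is nonnegative, and we evaluate it at $x=\bar x$.
\end{proof}

Let $r_*=1/(1+\|f'\|_{L^\infty})$. Taking $h=f(0)y-u$, we obtain, for $0\le\tau<f(0)$ and $r\le r_*$,
\begin{equation}\label{closed}
u\le\tau y+c_n(f(0)-\tau)r\ \text{ in }B_r^+\quad\Longrightarrow\quad u\le0\ \text{ on }B^n_{r/2}.
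\end{equation}

Let $D\subset\{y>0\}$ be a bounded Lipschitz domain. A nonnegative $h\in H^1(D)\cap C(\overline D)$ is a \emph{subsolution} if it is subharmonic and $\partial_yh\ge f(h)$ on the flat boundary where $h>0$. It is a \emph{supersolution} if it is superharmonic and $\partial_yh\le f(h)$ on the flat boundary. The next lemma follows \cite{BN}.

\begin{lemma}\label{sweep}
Let $\underline u$ be a subsolution and $\overline u$ a supersolution, with $\underline u\le\overline u$ on $\partial D\cap\{y>0\}$. If the measure of $\{\underline u>\overline u\}$ is small, depending on $n$ and $\|f'\|_{L^\infty}$, then $\underline u\le\overline u$ in $D$.

Consequently, the inequality $\underline u\le\overline u$ is preserved along a continuous deformation of $(D,\underline u,\overline u)$, as long as the boundary inequality holds and is strict somewhere.
\end{lemma}

\begin{proof}
Testing with $\xi=(\underline u-\overline u)^+$ gives
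\[
\|\nabla\xi\|_{L^2}^2\le\|f'\|_{L^\infty}\int_{\R^n}\xi^2\le2\|f'\|_{L^\infty}\|\xi\|_{L^2}\|\nabla\xi\|_{L^2}\le C|\{\xi>0\}|^{\frac1{n+1}}\|\nabla\xi\|_{L^2}^2,
\]
so $\xi=0$. Along a deformation, the set of parameters with $\underline u\le\overline u$ is closed. For such a parameter $\underline u<\overline u$ in $D$ by the strong maximum principle, so the first part applies to nearby parameters.
\end{proof}

Let $X$ be a compactly supported $C^1$ vector field tangent to $\R^n$. Integrating the divergence of $\frac12|\nabla u|^2X-(X\cdot\nabla u)\nabla u$, and using that $\partial_yu\,\nabla_xu=\nabla_xF(|u|)$ a.e.\ on $\R^n$, we get
\begin{equation}\label{stat}
\int_{\{y>0\}}\Big(\frac12|\nabla u|^2\operatorname{div}X-\nabla u\cdot DX\,\nabla u\Big)+\int_{\R^n}\chi\operatorname{div}_xX=0,\qquad\chi=F(|u|).
\end{equation}

\begin{lemma}\label{strong}
Let $u_k$ be solutions, for possibly different laws $F_k$, converging locally uniformly to $v$. Then $u_k\to v$ in $H^1_{loc}$. If $F_k(|u_k|)\to\chi$ weakly$^*$ in $L^\infty$, then $(v,\chi)$ satisfies \eqref{stat}.
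\end{lemma}

\begin{proof}
Since $u_k^\pm$ are subharmonic and locally bounded, the measures $\Delta u_k$ have locally bounded mass. For $d=u_k-u_j$ we get $\int\zeta|\nabla d|^2=\frac12\int d^2\Delta\zeta-\int\zeta d\,\Delta d\to0$.
\end{proof}

For nonnegative solutions of the combustion problem, the next estimate is in \cite{PSS}. We use the blow-up method of \cite{TVZ}.

\begin{proposition}\label{holder}
If $u$ is a solution in $B_R^+$ with $|u|\le M\sqrt R$, then $[u]_{C^{0,1/2}(B_{3R/4})}\le C(n,M)$.
\end{proposition}

\begin{proof}
Let $d$ be the distance from $\partial B_{7/8}$. If the statement fails, there are $R_k$-solutions in $B_1$ with $|u_k|\le M$ and
\[
L_k:=\max_{z,z'\in\overline{B_{7/8}}}\min\{d(z),d(z')\}^{1/2}\,\frac{|u_k(z)-u_k(z')|}{|z-z'|^{1/2}}\to\infty .
\]
Let $z_k,z_k'$ attain the maximum, and set $s_k=|z_k-z_k'|$ and $a_k=|u_k(z_k)-u_k(z_k')|$. Then $s_k/d(z_k)\to0$ and $s_k/a_k^2\to0$. The functions $v_k(z)=u_k(z_k+s_kz)/a_k$ have $C^{0,1/2}$ seminorm at most $1+o(1)$ on compact sets, and oscillation at least $1$ in $\overline{B_1}$. They solve \eqref{eq}, relative to a translated plane, for concave laws with $\sup F_k\le Cs_k/a_k^2\to0$. In particular $\sup_t tf_k(t)\to0$.

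If the plane escapes to infinity or $|v_k(0)|\to\infty$, then a subsequence of $v_k-v_k(0)$ tends to a nonconstant entire harmonic function of sublinear growth, which is impossible. So, after a translation, $v_k\to v$, where $v$ is even, nonconstant, globally $C^{0,1/2}$, and harmonic outside $Z=\{y=0,\,v=0\}$. Hence $\Delta v^2=2|\nabla v|^2$, and \eqref{stat} holds with $\chi=0$.

By Almgren's classical computation, these two identities imply that for $p\in Z$ the frequency
\[
N(r)=\frac{r\int_{B_r(p)}|\nabla v|^2}{\int_{\partial B_r(p)}v^2}=\frac r2\frac{d}{dr}\log\Big(r^{-n}\int_{\partial B_r(p)}v^2\Big)
\]
is nondecreasing, and is constant only if $v$ is homogeneous about $p$. Since $|v|\le|z-p|^{1/2}$, we have $N(0^+)\ge1/2\ge N(\infty)$. Thus $(z-p)\cdot\nabla v=v/2$ for all $p\in Z$, and $v$ is invariant in the direction $p-q$ for all $p,q\in Z$. So $Z$ is empty or an affine subspace. If $Z\ne\R^n$, it is removable. If $Z=\R^n$, the odd reflection of $v$ is harmonic. Both cases contradict Liouville's theorem.
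\end{proof}

We now exclude microcracks where the fracture energy is small.

\begin{lemma}\label{clean}
There is $\delta_1>0$ such that, if $r\ge1$, $|u|\le\delta_1\sqrt r$ in $B_r$, and $\int_{B^n_r}F(|u|)\le\delta_1r^n$, then $u(0)=0$.
\end{lemma}

\begin{proof}
Fix $\zeta\in C_c^\infty(B_{3/4})$ with $0\le\zeta\le1$ and $\zeta=1$ in $B_{1/2}$, and set
\[
S(s)=\sup_{B_s}|u|,\qquad e(s)=s^{-1/2}S(s),\qquad m(s)=s^{-n}\int_{\R^n}F(|u|)\zeta(x/s)\,dx .
\]
By \eqref{stat} with $X=\zeta(z/s)z$ and by \eqref{cacc}, $|s\,m'(s)|\le Ce(s)^2$.

Since $F(t)\ge F(1)\min\{t,1\}$, we have $\int_{B^n_{s/2}}|u|\le C(1+S(s))m(s)s^n$. In $B^+_{s/4}$, the function $|u|$ is at most $CS(s)y/s$ plus the Poisson integral of $|u|1_{B^n_{s/2}}$. Averaging over $B_{2\theta s}$ and using that $|u|$ is subharmonic, we find for $\theta\le1/8$
\[
e(\theta s)\le C\theta^{1/2}e(s)+C_\theta\,m(s)\big(e(s)+s^{-1/2}\big).
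\]
Fix $\theta$ with $C\theta^{1/2}\le1/4$, and let $s_j=\theta^jr$. As long as $s_j\ge r_*$ and $m(s_j)\le2\delta_1$, we have $e(s_{j+1})\le e(s_j)/2+C\delta_1s_j^{-1/2}$. Hence $\sum_{i\le j+1} e(s_i)\le C\delta_1$, and $m(s_{j+1})\le\delta_1+C\delta_1^2\le2\delta_1$. So the induction reaches the first $s_j<r_*$, and there $|u|\le C\delta_1$. We conclude by \eqref{closed} with $\tau=0$, applied to $\pm u$.
\end{proof}

\begin{lemma}\label{limit}
Let $u_k$ be $r_k$-solutions with $r_k\to\infty$. Suppose that $u_k\to v$ locally uniformly and $F_{r_k}(|u_k|)\to\chi$ weakly$^*$, either in $B_1$ or in the whole space.
\begin{itemize}
\item[(a)] Near points of $\R^n$ where $v\ne0$, the convergence is $C^1$, $\partial_yv=0$, and $\chi=\pi/8$.
\item[(b)] If $v=\chi=0$ on an open set of $\R^n$, then $u_k=0$ on each of its compact subsets for large $k$.
\item[(c)] If $v=\beta U_0(z-a\e_n)$ with $\beta>0$, then $\chi=\frac\pi8(1-\beta^2)$ on $\{x_n<a\}$.
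\item[(d)] Let $v=v(x_n,y)$ be entire and nondecreasing in $x_n$, with $0\le v\le C|z|^{1/2}$. If $0\in\partial K_{u_k}$ for all $k$, and $\chi=0$ on a nonempty open set, then $v=U_0$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) holds because $f_r\to0$ in $C^1$ and $F_r\to\pi/8$ away from zero. In (b) we have $|v|\le C|y|$ near the compact set, so Lemma~\ref{clean} applies in balls of a small fixed radius.

For (c), integrate by parts outside $\{\rho<\eps\}$ and let $\eps\to0$. Since $\int_0^\pi\frac14\cos^2\frac\phi2\,d\phi=\frac\pi8$, the pair $(v,\frac\pi8\beta^21_{\{x_n>a\}})$ satisfies \eqref{stat}. Hence $\chi-\frac\pi8\beta^21_{\{x_n>a\}}$ is constant, and (a) determines the constant.

In (d), if $v=0$ on $\R^n$, then $v\equiv0$ by Liouville's theorem and $\chi\equiv0$ by \eqref{stat}. Then (b) contradicts $0\in\partial K_{u_k}$. So $K_v=\{x_n>a\}$ with $a\ge0$. Thus $v$ is a positive harmonic function in a slit plane, vanishing on the slit, and so $v=\beta U_0(z-a\e_n)$. Now (c) gives $\beta=1$, and (b) gives $a=0$.
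\end{proof}

The first step of the next proof is the separation of phases. It is proved in \cite{ALP} for linear $g$ and in \cite{CCF} for thin strips.

\begin{lemma}\label{deriv}
Every solution is locally $H^2$ up to $\R^n$, and $\partial_eu$ is a Jacobi field for every $e\in\R^n$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} We show that, if $u(0)=0$, then $u(\cdot,0)$ does not change sign near $0$.

The measure $\Delta u$ has bounded density on $\R^n$. In $B_r$, the potential of its part in $B_{2r}$ has oscillation $O(r)$, and the rest of $u$ has Hessian $O(1/r)$. So $|u-p_r\cdot x|\le Cr$ in $B_r$ for some $p_r\in\R^n$. If $|p_r|$ is large, Poincar\'e's inequality gives $\Phi_u(r)\ge c|p_r|^4$. By (ACF), $p_r$ is bounded, that is, $|u|\le C|z|$.

The functions $u(rz)/r$ have bounded Neumann data. Along a sequence $r\to0$ they converge, locally uniformly and in $H^1_{loc}$, to some $v$ with $\Phi_v\equiv\Phi_u(0^+)$ and $\partial_yv=f(0)$ on $\R^n\cap\{v>0\}$. As $v$ is even, this excludes the second alternative in (ACF). So $v$ has one sign, and \eqref{closed} applies to $u$ or to $-u$.

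\textbf{Step 2.} We conclude. The difference $d_t=u(\cdot+te)-u$ satisfies $d_t\,\partial_yd_t\ge-\|f'\|_{L^\infty}d_t^2$ on $\R^n$. By the Caccioppoli and trace inequalities, $d_t/t$ is bounded in $H^1_{loc}$. Since $u$ is harmonic, it is locally $H^2$. For $t>0$ the functions $t^{-1}\min\{d_t^+,d_{-t}^-\}$ are continuous, are bounded in $H^1_{loc}$, and tend to $(\partial_eu)^+$. By Step 1 they vanish on any compact part of $\Lambda_u$ when $t$ is small. The same holds for $-e$, so $\partial_eu$ is admissible. Differentiating the boundary condition gives $\cB\partial_eu=0$.
\end{proof}

\section{Lipschitz regularity of flat free boundaries}

A \emph{flat sequence} is a sequence of $r_k$-solutions in $B_1$, with $r_k\to\infty$, that converges uniformly to $U_0$. We set $w_k=\partial_nu_k$. By Lemma~\ref{limit}, $u_k$ eventually vanishes on compact subsets of $B_1^n\cap\{x_n<0\}$. Using odd reflection there, and Lemma~\ref{limit}(a) on the other side, we get
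\begin{equation}\label{away}
\nabla_xu_k/W\to\e_n\quad\text{locally uniformly in }B_1\setminus\Gamma_0 .
\end{equation}
Here and below, quotients are considered where the denominator is positive.

\begin{proposition}\label{lip}
Let $(u_k)$ be a flat sequence, $S\subset B_1$ compact, and $\eta>0$. For large $k$,
\[
u_k>0,\qquad w_k>0,\qquad|\nabla'u_k|\le\eta w_k\qquad\text{in }S\setminus\Lambda_{u_k}.
\]
\end{proposition}

The proof needs two lemmas.

\begin{lemma}\label{spheres}
Let $(u_k)$ be a flat sequence, $S\subset B_1$ compact, and $s>0$ small. For large $k$ we have $u_k\ge|y|/4$ in $S$, and
\[
|\nabla'u_k|+u_k/s\le C(n)\,w_k\qquad\text{in }S\cap\{\rho\le s\}\setminus\Lambda_{u_k}.
\]
\end{lemma}

\begin{proof}
We drop the index $k$, which is always large.

\textbf{Step 1.} We show that $u\ge y/4$ and $y\,\partial_yu\ge-u/4$ in $S\cap\{y>0\}$.

We have $u\ge y/2-o(1)$, and $\partial_yu\le0$ on $\R^n\cap\{u<0\}$. So Lemma~\ref{barrier}, in small half-balls, gives the first bound. In particular $u$ is subharmonic, so $\partial_yu\ge0$ on $\R^n$. By Lemma~\ref{deriv}, the extension by zero of $(\partial_yu)^-$ to $\{y<0\}$ is subharmonic. It tends to zero in $L^2_{loc}$, because $\partial_yU_0\ge0$, and hence locally uniformly. The second bound follows.

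\textbf{Step 2.} We compare $u$ with its Kelvin transforms.

Let $p=(p',1,0)$ with $|p'|\le\tau$. For $1-\tau<\lambda<1+\tau$, set
\[
D_\lambda=B_\lambda(p)\cap\{x_n<\tau,\ y>0\},\quad J=\frac{\lambda^2}{|z-p|^2},\quad z^\lambda=p+J(z-p),\quad u^\lambda(z)=J^{\frac{n-1}2}u(z^\lambda).
\]
Fix $\tau=\tau(n)$ so small that the segments $[z,z^\lambda]$, $z\in\overline{D_\lambda}$, lie in $B_{1/(2n)}$. The function $u^\lambda$ is harmonic in $D_\lambda$, where $J\ge1$. Where its trace is positive,
\[
\partial_yu^\lambda=J^{\frac{n+1}2}f_{r_k}\big(J^{-\frac{n-1}2}u^\lambda\big)\ge f_{r_k}(u^\lambda),
\]
because $f$ is nonnegative and nonincreasing. So $u^\lambda$ is a subsolution.

Write $\hat u=|z-p|^{(n-1)/2}u$, so that $u^\lambda(z)\le u(z)$ means $\hat u(z^\lambda)\le\hat u(z)$. Equality holds on $\partial B_\lambda(p)$. In $B_{1/(2n)}$ we have
\[
(z-p)\cdot\nabla U_0+\tfrac{n-1}2U_0=(n\rho-1)W\le-W/2 .
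\]
Thus $\hat U_0$ is nonincreasing along rays from $p$, and decreases at a definite rate in $\{x_n\ge\tau/2\}$. Let $z\in\partial D_\lambda\cap B_\lambda(p)$ with $x_n=\tau$. If $[z,z^\lambda]\subset\{x_n\ge\tau/2\}$, then $\hat u(z^\lambda)<\hat u(z)$ by $C^1$ convergence. Otherwise $\hat U_0(z)-\hat U_0(z^\lambda)\ge c(n)$, and the same follows from uniform convergence. This holds for large $k$, uniformly in $p$ and $\lambda$.

Since $|D_\lambda|\to0$ as $\lambda\to1-\tau$, Lemma~\ref{sweep} gives $u^\lambda\le u$ in $D_\lambda$ for all $\lambda$.

\textbf{Step 3.} We conclude. Given $z\in B^+_{\tau/4}$ and $|q|\le\tau/4$, choose $p'=x'+q$ and $\lambda=|z-p|$. By Step 2 the radial derivative of $\hat u$ at $z$ is nonpositive. With Step 1, this gives
\[
(1-x_n)w+q\cdot\nabla'u\ge y\,\partial_yu+\tfrac{n-1}2u\ge\tfrac14u .
\]
Hence $|\nabla'u|+u\le Cw$ in $B^+_{\tau/4}$. We apply this to $u_{x_0,5s/\tau}$ with $x_0\in\Gamma_0$, which tends to $U_0$ uniformly in $x_0$.
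\end{proof}

If $w=\partial_nu$ is positive outside $\Lambda_u$ in a neighborhood of the support of $\xi\in\cV$, then
\begin{equation}\label{picone}
\int_{\{y>0\}} w^2|\nabla(\xi/w)|^2\le Q(\xi,\xi).
\end{equation}
Indeed, for test functions the identity $Q(w,\xi^2/w)=0$ gives equality, and the general case follows from Fatou's lemma. The next lemma says that Jacobi fields do not concentrate on the front.

\begin{lemma}\label{noconc}
Let $(u_k)$ be a flat sequence, and let $h_k$ be Jacobi fields of $u_k$ in $B_b\subset B_1$. Assume that on each compact set $h_k/w_k$ is uniformly bounded for large $k$. If $\limsup_k\sup_Sh_k/w_k\le m$ for all compact $S\subset B_b\setminus\Gamma_0$, then the same holds for all compact $S\subset B_b$.
\end{lemma}

\begin{proof}
Subtracting $mw_k$, we assume $m=0$, and we drop the index $k$. We work at a point of $\Gamma_0$, taken as the origin; all bounds are locally uniform with respect to this point. Let $T=\{|x'|<l,\ \rho<s\}\Subset B_b$, with $l$ fixed and $s$ small, and let $h\le Lw$ in $T$, with $L$ independent of $s$. Define
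\[
\Psi=|z|^2w-2x_n\,z\cdot\nabla u-(n-1)x_nu-(n+1)s\,u+C_1s^2w .
\]
The first three terms are the variation of $u$ under a special conformal transformation, and their sum is harmonic. By Lemma~\ref{deriv}, $\Psi$ is admissible. With $f$ and $f'$ evaluated at $u$, we compute on $K_u\cap T$
\[
\cB\Psi=-x_n\big[(n+1)f-(n-1)uf'\big]-(n+1)s\,(f-uf')\le0,
\]
since $|x_n|<s$ and $f\ge0\ge f'$.

By Lemma~\ref{spheres} and the gradient estimate for positive harmonic functions, $|\nabla'u|\le Cw$ and $|y\,\partial_yu|\le Cu\le Csw$ in $T$. So, for a suitable $C_1=C_1(n)$,
\[
\tfrac12|x'|^2w\le\Psi\le2(|x'|^2+C_1s^2)w\quad\text{in }T .
\]
Given $\eps>0$, for large $k$ the function $H=h-\eps w-2Ll^{-2}\Psi$ is nonpositive on $\partial T$, and $\cB H\ge0$. Then $\xi=H^+1_T$ belongs to $\cV$ and $Q(\xi,\xi)=Q(H,\xi)\le0$. By \eqref{picone}, $\xi=0$. On $T\cap\{x'=0\}$ this gives $h/w\le\eps+4LC_1s^2/l^2$, and $\eps,s$ are arbitrarily small.
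\end{proof}

\begin{proof}[Proof of Proposition~\ref{lip}]
By \eqref{away} and Lemma~\ref{spheres}, $u_k$ and $w_k$ are positive outside $\Lambda_{u_k}$, and $\nabla'u_k/w_k$ is locally bounded. Apply Lemma~\ref{noconc} to $\pm\partial_iu_k$, $i<n$, with $m=0$.
\end{proof}

Flatness now propagates down to the cohesive length.

\begin{lemma}\label{scales}
For every $\eta\in(0,1]$ there are $\delta,r_0>0$ such that, if $R\ge r_0$ and $|u-U_0|\le\delta\sqrt R$ in $B_R$, then
\begin{equation}\label{cone}
u>0,\qquad w:=\partial_nu>0,\qquad|\nabla'u|\le\eta w\qquad\text{outside }\Lambda_u
\end{equation}
in $B_{3R/4}$. Moreover, $|u_{x_0,r}-U_0|\le\eta$ in $B_1$ for all $x_0\in\partial K_u\cap B_{R/2}$ and $r_0\le r\le R/4$.
\end{lemma}

\begin{proof}
The first claim is Proposition~\ref{lip}. Suppose that the second fails for $u_k,x_k,r_k$, with $\delta_k\to0$ and $r_k\to\infty$. Since $x_k/R_k$ approaches $\Gamma_0$, we must have $r_k/R_k\to0$. By Propositions~\ref{holder} and~\ref{lip}, a subsequence of $(u_k)_{x_k,r_k}$ tends to some $v(x_n,y)\ge0$, nondecreasing in $x_n$. By \eqref{cone}, these functions vanish on $B_1^n\cap\{x_n<-|x'|\}$. Lemma~\ref{limit}(d) gives $v=U_0$, a contradiction.
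\end{proof}

\section{Curvature estimates}

The goal of this section is the following.

\begin{proposition}\label{curv}
Let $u$ be as in Theorem~\ref{flat}, with $\delta$ small and $R_0$ large. Then $K_u=\{x_n>\gamma(x')\}$ in $B^n_{R/8}$, with $R\|D^2\gamma\|_{L^\infty}+R^{1+\alpha}[D^2\gamma]_{C^{0,\alpha}}\le C$. Moreover,
\begin{equation}\label{tilt}
|\nabla'u+w\nabla\gamma(0)|\le C\,\frac{|z|}R\,w\qquad\text{in }B^+_{R/4}.
\end{equation}
\end{proposition}

We first describe the limit equation and the behavior of $u$ at small scales. Expansions of the following type appear in \cite{DR,DS}.

\begin{lemma}\label{expand}
Let $h$ be even and harmonic in $B_1\setminus\Lambda_0$, with $|h|\le W$. Then
\[
q(x',\rho):=\frac2\pi\int_0^\pi\frac hW\cos^2\frac\phi2\,d\phi
\]
is harmonic in the variables $(x',\rho)$ for $\rho>0$. There are $C=C(n)$ and $|c|\le C$ such that
\[
|h-qW-cU_1|\le C|z|^2U_0,\qquad|h/W-q|\le C|z|^2\qquad\text{in }B_{1/C}.
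\]
\end{lemma}

\begin{proof}
Expand $h=\sum_{j\ge0}\psi_j(x',\rho)\rho^{j+1/2}\cos(j+\frac12)\phi$. The first term is $qW$, with $q=2\rho\psi_0$. We have
\[
\Delta_{x'}\psi_j+\partial_{\rho\rho}\psi_j+\frac{2j+2}\rho\,\partial_\rho\psi_j=0,\qquad|\psi_j|\le\rho^{-j-1}.
\]
For $j=0$ this says that $q$ is harmonic. In general, $\psi_j$ is a harmonic function in the unit ball of $\R^{n-1}\times\R^{2j+3}$, away from the axis $\{\rho=0\}$. For $j\ge1$ it is $o(\rho^{-2j-1})$, so the axis is removable. The mean value formula gives $|\psi_j|\le C^j$ and $|\nabla\psi_1|\le C$ in $B_{1/2}$. We take $c=\frac32\psi_1(0)$ and sum, using $|\cos(j+\frac12)\phi|\le(2j+1)\cos\frac\phi2$.
\end{proof}

For $y\ge0$ we set
\[
u^\circ=u-f(0)y,\qquad\Omega=x'w-x_n\nabla'u .
\]
The components of $\Omega$ are Jacobi fields, generated by rotations. The function $u^\circ$ is admissible, and $|\cB u^\circ|\le2\|f'\|_{L^\infty}u$ when $u\ge0$.

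\begin{lemma}\label{small}
Let $r_k\to0$, $\eta_k\to0$, and $L_k\to\infty$. Let $u_k$ be solutions with $0\in\partial K_{u_k}$ that satisfy \eqref{cone}, with $\eta=\eta_k$, in $B_{L_kr_k}$. Set $m_k=\sqrt2\,w_k(r_k\e_{n+1})$. Then, locally uniformly in $\{y\ge0\}$,
\[
\tilde w_k(z):=\frac{w_k(r_kz)}{m_k}\to U_0,\qquad\tilde u_k(z):=\frac{u_k^\circ(r_kz)}{r_km_k}\to U_1 .
\]
Moreover, on the rescaled cracks $\partial_y\tilde w_k$ and $\partial_y\tilde u_k$ tend to zero locally uniformly.
\end{lemma}

\begin{proof}
The rescaled cracks are epigraphs of $\eta_k$-Lipschitz functions vanishing at $0$. The $\tilde w_k$ are positive harmonic functions in large half-balls, with $\tilde w_k(\e_{n+1})=U_0(\e_{n+1})$. So they are bounded in $L^1_{loc}$ up to $\R^n$. On the crack, $|\partial_y\tilde w_k|\le Cr_k\tilde w_k$. By (DG), a subsequence converges locally uniformly to a nonnegative function that is harmonic outside $\Lambda_0$ and vanishes on $\Lambda_0$. The limit is independent of $x'$, because $\nabla'\tilde w_k=\partial_n\nabla'\tilde u_k$ and $\nabla'\tilde u_k\to0$. Hence it is $U_0$.

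Thus $\nabla_x(\tilde u_k-U_1)\to0$, and $\tilde u_k\to U_1$ on $\R^n$. On the crack, $|\partial_y\tilde u_k|\le Cr_k\tilde u_k\to0$. Take $\psi\in C_c^\infty(\R^n\cap\{x_n>0\})$ with integral one, and let $b_k(y)=\int(\tilde u_k-U_1)\psi\,dx$. Then $b_k(0)$, $b_k'(0)$, and $b_k''=\int\nabla_x(\tilde u_k-U_1)\cdot\nabla\psi\,dx$ all tend to zero. So $b_k\to0$, and $\tilde u_k\to U_1$.
\end{proof}

\begin{lemma}\label{step}
There are $\theta,\eta\in(0,1/4)$ and $C_0$ with the following property. Let $0\in\partial K_u$, let \eqref{cone} hold in $B_{\max\{r,1\}}$, and let $h$ be admissible with $|h|\le w$ in $B_r$. Assume that either
\begin{itemize}
\item[(a)] $r\ge1/\eta$, $|u-U_0|\le\eta\sqrt r$ in $B_r$, and $\cB h=0$; or
\item[(b)] $r\le\eta$ and $|\cB h|\le\eta r^{-2}u$.
\end{itemize}
Then there are $a,c\in\R$ and $b\in\R^{n-1}$, with $|a|+r|b|+r|c|\le C_0$ and with $c=0$ in case {\rm(a)}, such that
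\[
|h-aw-b\cdot\Omega-c\,u^\circ|\le\theta^{1+\alpha}w\qquad\text{in }B^+_{\theta r}.
\]
Moreover, $|u^\circ|\le3rw$ in $B^+_{r/2}$ whenever $r\le\eta$.
\end{lemma}

\begin{proof}
The constants $C_0$ and $\theta$ will depend only on $n$ and $\alpha$. It is enough to show that any sequence of data with $\eta_k\to0$ has a subsequence that satisfies the conclusion.

\textbf{Case (a).} After rescaling, $(u_k)$ is a flat sequence with Jacobi fields $|h_k|\le w_k$ in $B_1$. By the estimates that gave \eqref{away}, along a subsequence $h_k/w_k\to h/W$ locally uniformly in $B_1\setminus\Gamma_0$, with $h$ as in Lemma~\ref{expand}.

We claim that $\partial_\rho q=0$ on $\{\rho=0\}$. For Lipschitz $\varphi$ with compact support in $B_1$,
\[
0=Q(h_k,\varphi w_k)-Q(w_k,\varphi h_k)=\int_{\{y>0\}} w_k^2\,\nabla(h_k/w_k)\cdot\nabla\varphi .
\]
By \eqref{jac} and \eqref{picone}, $w_k\nabla(h_k/w_k)$ is bounded in $L^2_{loc}(B_1)$. By Lemma~\ref{strong}, $w_k\to W$ in $L^2_{loc}(B_1)$. Hence $W\nabla(h/W)\in L^2_{loc}$ and $\int W^2\nabla(h/W)\cdot\nabla\varphi=0$. Now $W^2dz=\frac14\cos^2\frac\phi2\,dx'd\rho\,d\phi$. Choosing $\varphi=\varphi(x',\rho)$, we get $\int\nabla q\cdot\nabla\varphi\,dx'd\rho=0$, which is the claim.

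By even reflection of $q$ and Lemma~\ref{expand}, $|h/W-a-b\cdot x'|\le C|z|^2$ near $0$, with $|a|+|b|\le C$. Also, $\Omega_k/w_k\to x'$ uniformly. Lemma~\ref{noconc} in $B_{2\theta}$ gives
\[
\limsup_k\ \sup_{B_\theta}|h_k-aw_k-b\cdot\Omega_k|/w_k\le4C\theta^2<\theta^{1+\alpha}
\]
for small $\theta$.

\textbf{Case (b).} We use Lemma~\ref{small}, and set $\tilde h_k(z)=h_k(r_kz)/m_k$. On the crack, $|\partial_y\tilde h_k|\le Cr_k\tilde w_k+\eta_k\tilde u_k\to0$. By (DG), a subsequence converges locally uniformly in $B_1$ to some $h$, harmonic outside $\Lambda_0$, with $|h|\le U_0=2\rho W$. In Lemma~\ref{expand} we now have $|q|\le2\rho$, and odd reflection of $q$ gives
\[
|h-(a+b\cdot x')U_0-cU_1|\le C|z|^2U_0
\]
near $0$, with $|a|+|b|+|c|\le C$. Let $\tilde\Omega_k=x'\tilde w_k-x_n\nabla'\tilde u_k$. The two functions
\[
\theta^{1+\alpha}\tilde w_k\pm\big(\tilde h_k-a\tilde w_k-b\cdot\tilde\Omega_k-c\,\tilde u_k\big)
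\]
converge uniformly in $B^+_{2\theta}$. For small $\theta$ their limits are at least $(\theta^{1+\alpha}-4C\theta^2)U_0\ge\theta^{1+\alpha}y/4$. Their traces vanish outside the crack, and on the crack their normal derivatives tend to zero. By Lemma~\ref{barrier} they are nonnegative in $B_\theta^+$ for large $k$. The same argument for $3\tilde w_k\pm\tilde u_k$ in $B_1^+$ proves the last assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{curv}]
Take $\eta$ from Lemma~\ref{step}, and then $\delta$ and $r_0\ge1/(\theta\eta)$ from Lemma~\ref{scales}. By \eqref{cone}, in $B_{R/2}^n$ the crack is the epigraph of an $\eta$-Lipschitz function $\gamma$. Fix $i<n$ and a point of $\partial K_u\cap B_{R/2}$, which we take as the origin.

\textbf{Step 1.} We expand $\partial_iu$ at this point.

Starting from $h=\partial_iu$, apply case (a) of Lemma~\ref{step} repeatedly, at the radii $\theta^jR/4\ge r_0$. This gives Jacobi fields $\partial_iu-a_jw-b_j\cdot\Omega$ bounded by $\theta^{j(1+\alpha)}w$ in $B_{\theta^jR/4}$. The last one is bounded by $E_0w$ in $B_1$, with $E_0=CR^{-1-\alpha}$.

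We continue with case (b), at the radii $r_j=\theta^j\bar r$ and with the bounds $E_j=\theta^{j(1+\alpha)}E_0$. After $j$ steps the coefficient of $u^\circ$ is at most $C_0\sum_l E_l/r_l\le CE_0/\bar r$. So the remainder $h_j$ satisfies
\[
|\cB h_j|\le CE_0\,u/\bar r\le\eta E_jr_j^{-2}u,
\]
provided that the constant $\bar r\le\eta$ is small. Hence the iteration never stops.

We have $|\Omega|\le2|z|w$, and $|u^\circ|\le C|z|w$ in $B^+_{\bar r/2}$. Summing the increments, we find $a,b,c$ with $|a|+R|b|+R|c|\le C$ and
\begin{equation}\label{taylor}
\big|\partial_iu-aw-b\cdot\Omega-c\,u^\circ1_{B_{\bar r/2}}\big|\le C(|z|/R)^{1+\alpha}w\qquad\text{in }B^+_{R/4}.
\end{equation}

\textbf{Step 2.} We conclude. By \eqref{taylor}, $|\partial_iu/w-a|\le C|z|/R$. This holds for each $i<n$, so the cone of directions of $\R^n$ in which $u$ increases opens to a half-space at the origin. Therefore $\gamma$ is differentiable there, with $\partial_i\gamma(0)=-a$. This proves \eqref{tilt}.

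The same holds at every point of the front in $B_{R/2}$. So, as $z$ tends to such a point $(x',\gamma(x'),0)$, we have $\nabla'u/w\to-\nabla\gamma(x')$ and $u^\circ/w\to0$. Hence $\nabla\gamma$ is $(C/R)$-Lipschitz, and \eqref{taylor} gives
\[
\big|\partial_i\gamma(x')-\partial_i\gamma(0)+b\cdot\big(x'+\gamma(x')\nabla\gamma(x')\big)\big|\le C(|x'|/R)^{1+\alpha}.
\]
The term $b\cdot\gamma\nabla\gamma$ differs from a linear function by at most $C|x'|^2/R^2$. Thus at every point $\nabla\gamma$ has an affine approximation with error $C(|x'|/R)^{1+\alpha}$, and the $C^{2,\alpha}$ bound follows.
\end{proof}

\section{Blow up limits and the universal profile}

The next lemma is the only place where stability is used.

\begin{lemma}\label{oned}
Let $n=2$. Let $u_k$ be stable $r_k$-solutions, for arbitrary $r_k>0$, that converge locally uniformly in the whole space to $v$.
\begin{itemize}
\item[(a)] If $\int_{B_r}|\nabla_xv|^2\le Cr^2$ for $r\ge1$, then after a rotation $v=v(x_n,y)$ is nondecreasing in $x_n$.
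\item[(b)] If $|v|\le C|z|^{1/2}$, then after a rotation and a change of sign the same holds, and $v\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $h_k=\partial_eu_k$ and $h=\partial_ev$, with $e\in\R^2$. Let $\varphi\in C_c^\infty(\{y>0\})$, and let the cut-off $\zeta$ equal $1$ on its support. The form $Q$ is nonnegative on $\cV$, and $Q(\zeta|h_k|,\zeta|h_k|)=Q(\zeta h_k,\zeta h_k)$. By the Cauchy--Schwarz inequality and \eqref{jac},
\[
\Big(\int\nabla|h_k|\cdot\nabla\varphi\Big)^2\le\int h_k^2|\nabla\zeta|^2\int|\nabla\varphi|^2 .
\]
By Lemma~\ref{strong} this passes to the limit. For $\zeta=\min\{1,(2-\log|z|/\log L)^+\}$ we have $\int h^2|\nabla\zeta|^2\le C/\log L$. Letting $L\to\infty$, we see that $|h|$ is harmonic in $\{y>0\}$. So each $\partial_ev$ vanishes there either everywhere or nowhere. Choosing $e$ orthogonal to $\nabla_xv$ at one point proves (a).

In (b), the energy bound follows from \eqref{cacc}. Moreover $\Phi_v(r)\le Cr^{-2}$, so $\Phi_v\equiv0$ by (ACF), and $v$ has one sign.
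\end{proof}

\begin{lemma}\label{unit}
Let $n=2$, and let $u_k$ be stable solutions in $B_{R_k}$, with $R_k\to\infty$, $|u_k|\le M\sqrt{R_k}$, and $0\in\partial K_{u_k}$. After a rotation and a change of sign, a subsequence converges locally uniformly to $U(x_n-a,y)$, where $U$ is a profile and $a\ge0$.
\end{lemma}

\begin{proof}
By Proposition~\ref{holder}, a subsequence converges to an entire solution $v$ with $|v|\le C|z|^{1/2}$. By \eqref{closed}, $v\not\equiv0$. So its trace is not zero, by Liouville's theorem, and Lemma~\ref{oned}(b) concludes the proof.
\end{proof}

We may regard a profile $U$ as a solution that does not depend on $x'$. By Proposition~\ref{holder} and Lemma~\ref{limit}(d), $U_{0,r}\to U_0$ locally uniformly as $r\to\infty$. Hence, by the strong maximum principle, \eqref{away}, and (DG),
\begin{equation}\label{Us}
0<\partial_sU\le C(1+\rho)^{-1/2}\qquad\text{in }\{y>0\}.
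\end{equation}
We now show that an approximate solution in two variables is close to $U$. In the next lemma, balls are two-dimensional and $x_n=s$.

\begin{lemma}\label{rate}
Let $U$ be a profile. There are $\eta_1,C>0$ with the following property. Let $r_1\ge1/\eta_1$ and $0\le\kappa\le\eta_1/r_1$. Let $V\ge0$ be continuous, $H^1$, and $C^2$ away from the origin in the closure of $B^+_{2r_1}$. Suppose that $V$ satisfies the boundary conditions in \eqref{eq} with $K_V=\{s>0\}$, and that
\[
\partial_sV\ge0,\qquad|\Delta V|\le\kappa\,\partial_sV .
\]
If $|V-U_0|\le\eta_1\sqrt{r_1}$ in $B^+_{2r_1}$, then $|V-U|\le Cr_1^{-\alpha}(1+\rho)^{\frac12+\alpha}$ in $B^+_{r_1}$.
\end{lemma}

\begin{proof}
Denote by $P(r,t)$ the property $U(s-t,y)\le V\le U(s+t,y)$ in $B_r^+$.

\textbf{Step 1.} We find $\theta>0$ and $\eps\in(0,\theta/2)$ such that $P(r,t)$ implies $P(\theta r,\theta^{1+\alpha}t)$ whenever $r\ge1/\eps$, $t>0$, and $\kappa r^2/\eps\le t\le\eps r$.

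Consider a sequence of data with $\eps_k\to0$, rescaled to $B_1$. We obtain $V_k$ and $U^k=U_{0,r_k}$, with $t_k\to0$ and $\kappa_k/t_k\to0$. By \eqref{away}, for every $b\in\R$,
\begin{equation}\label{shift}
\frac{U^k(s+bt_k,y)-U^k(s,y)}{t_kW}\to b\quad\text{locally uniformly away from }0 .
\end{equation}
Hence $D_k=(V_k-U^k)/t_k$ satisfies $|D_k|\le(1+o(1))W$ there. Away from $0$, elliptic estimates bound $\nabla V_k$, so $\Delta D_k\to0$. On the negative axis $D_k=0$. On the positive axis $\partial_yD_k\to0$, because $f_{r_k}'\to0$. So along a subsequence $D_k/W\to D/W$ locally uniformly in $B_1\setminus\{0\}$, with $D$ as in Lemma~\ref{expand}.

Here $q$ depends only on $\rho$. With $a=q(\theta)$ we get $|D/W-a|\le C\theta^2$ on $\partial B_\theta$. Let $m_k^\pm=1\pm\kappa_k(s+1)$ and $a^\pm=a\pm2C\theta^2$. By \eqref{shift}, for large $k$,
\begin{equation}\label{arc}
U^k(s+a^-t_k,y)\le m_k^-V_k,\qquad m_k^+V_k\le U^k(s+a^+t_k,y)
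\end{equation}
on $\partial B_\theta$. We have $\Delta(m_k^\pm V_k)=m_k^\pm\Delta V_k\pm2\kappa_k\partial_sV_k$ and $0<m_k^-\le1\le m_k^+\le2$. So $m_k^+V_k$ is a subsolution and $m_k^-V_k$ is a supersolution.

For large $t$, $U^k(s+t,y)$ lies above $m_k^+V_k$ in $B^+_\theta$. Also $U^k(s-t,y)$ has zero trace there, so it lies below $m_k^-V_k$. Sliding by Lemma~\ref{sweep} and \eqref{Us}, we obtain \eqref{arc} in $B_\theta^+$. Comparing the cracks gives $a^-\le0\le a^+$. Hence $|a^\pm|\le4C\theta^2\le\theta^{1+\alpha}$ for small $\theta$, and the claim follows.

\textbf{Step 2.} We show that $P(r_1,\eps r_1)$ holds if $\eta_1$ is small.

Rescale to $r_1=1$, let $\eta_1\to0$, and call the two functions $V_1,V_2$, in either order. Locally in $B_2$ they differ from $U_0$ by $o(1)$, and by $o(1)y$ where $s\le-\eps/4$. We need $V_1(s,y)\le V_2(s+\eps,y)$ in $B_{3/2}^+$. For $s\ge-\eps/2$ this holds because $U_0(s+\eps,y)-U_0(s,y)\ge c$. For $s<-\eps/2$ it holds because $V_2$ is nondecreasing and $U_0(s+\eps/4,y)-U_0(s,y)\ge cy$.

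\textbf{Step 3.} We conclude. If $\eta_1\le\eps^2$, we obtain $P(\theta^jr_1,\eps\theta^{j(1+\alpha)}r_1)$ as long as $\theta^jr_1\ge1/\eps$. Together with \eqref{Us}, this gives the estimate.
\end{proof}

\begin{proposition}\label{profile}
There is exactly one profile.
\end{proposition}

\begin{proof}
Uniqueness follows from Lemma~\ref{rate}, with $\kappa=0$ and $r_1\to\infty$. For existence, let $n=2$ and minimize $\frac12\int_{B_1^+}|\nabla u|^2+\int_{B_1^n}F_R(|u|)$ with $u=Mx_1$ on the curved boundary. A minimizer is a stable $R$-solution with $|u|\le M$. Comparison with $Mx_1$ gives $\int|\nabla(u-Mx_1)|^2\le C$, independently of $M$ and $R$. So, for a large fixed $M$, the trace of $u$ takes both signs in $B^n_{1/2}$, and this ball contains a point of $\partial K_u$. We apply Lemma~\ref{unit} at this point, with $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{flat}]
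By Lemma~\ref{scales}, $|\nabla\gamma(0)|$ is as small as we wish if $\delta$ is small and $R_0$ is large. So, decreasing $\delta$, we may rotate and assume that $\nabla\gamma(0)=0$ in Proposition~\ref{curv}. This gives (i), and $|\nabla'u|\le C|z|w/R$ in $B_{R/4}^+$. In particular, Lemma~\ref{small} applies to $u$ along any sequence $r_k\to0$. Hence $\sup_{B^+_{r/2}}|u^\circ|/\sup_{B^+_r}|u^\circ|\to2^{-3/2}$, which gives (iii).

For (ii), let $V(s,y)=u(s\e_n,y)$. We claim that
\begin{equation}\label{second}
|\partial_{ii}u(z)|\le Cw(z)/R\qquad\text{for }i<n,\quad z=(s\e_n,y),\quad0<\rho\le R/8 .
\end{equation}
Indeed, $h=\partial_iu$ satisfies $|h|\le C\rho w/R$ in $B_{2\rho}$. If $y\ge\rho/8$, we use the interior gradient estimate for $h$ and Harnack's inequality for $w$. Otherwise we work in $B^+_{\rho/2}(s\e_n)$.

If $s<0$, both $h$ and $w$ vanish on the flat boundary. Then $|\partial_ih(z)|\le Cy\rho^{-2}\sup|h|$ and $w(z)\ge cy\rho^{-1}\sup w$, with suprema over $B^+_{\rho/4}(s\e_n)$.

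If $s>0$, both solve $\cB=0$ on the flat boundary. After scaling to unit size, the coefficient $\rho f'(u)$ is bounded in $C^{0,1/2}$. This follows from \eqref{g} and Proposition~\ref{holder}, since for $\rho\ge r_0$ Lemma~\ref{scales} gives $u\ge c\sqrt\rho$ there. The Schauder estimate for $h$ and Harnack's inequality for $w$ prove \eqref{second}.

The same local estimates, applied to $u$, give $|\nabla V|\le C\rho^{-1/2}$, so $V\in H^1$. By \eqref{second}, $|\Delta V|\le(C/R)\,\partial_sV$. We may assume $\eta\le\eta_1/2$ in Lemma~\ref{scales}. Then Lemma~\ref{rate} applies with $r_1=cR$, and gives (ii).
\end{proof}

\section{Regularity of the whole free boundary}

In this section $n=2$. We first prove a local form of Theorem~\ref{main}.

\begin{proposition}\label{local}
Let $u$ be a stable solution in $B_R^+$, with $|u|\le M\sqrt R$ and $0\in\partial K_u$. If $R$ is large, then after a rotation and a change of sign {\rm(i)--(iii)} hold with $R$ in place of $A$. All constants depend only on $g,\alpha,M$.
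\end{proposition}

\begin{proof}
Let $\delta$ be small enough for Theorem~\ref{flat}, and for Lemma~\ref{scales} with $\eta=1$. Let $d(r)$ be the distance in $L^\infty(B_1)$ from $u_{0,r}$ to the set of rotations of $\pm U_0$. By Theorem~\ref{flat}, it is enough to find $k$ such that, whenever $R\ge k^2$, we have $d(r)\le\delta$ for some $r\in[R/k,R]$.

Otherwise there are solutions $u_k$ with $R_k\ge k^2$ and $d_k>\delta$ on $[R_k/k,R_k]$. By Lemma~\ref{unit}, and since $U_{0,r}\to U_0$, along a subsequence $d_k(t_k)\to0$ for some $t_k\to\infty$ with $t_k\le k$. By continuity, $d_k(r_k)=\delta$ for some $r_k\in[t_k,R_k/k]$.

By Proposition~\ref{holder} and Lemma~\ref{oned}(b), we may assume that $(u_k)_{0,r_k}$ tends to an entire function $v(x_n,y)\ge0$, nondecreasing in $x_n$. By Lemma~\ref{scales} at scale $r_k$, along a subsequence the traces vanish on a fixed open set. Then $v=U_0$ by Lemma~\ref{limit}(d), which contradicts $d_k(r_k)=\delta$.
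\end{proof}

To handle loads of order $A$, we show that a wide crack under a large stress must be wider still.

\begin{lemma}\label{grow}
There are $C_1,c_1>0$ with the following property. Let $s\ge1$, and let $u\ge0$ be a solution in $B^+_{8s}$. If $u\ge\sqrt s$ on $B_s^n$ and $b:=\sup_{B_{s/2}}u\ge C_1\sqrt s$, then $u\ge c_1b\ge\sqrt{2s}$ on $B^n_{2s}$.
\end{lemma}

\begin{proof}
On $B_s^n$ we have $0\le\partial_yu=f(u)\le C/\sqrt s$. By Harnack's inequality for the Neumann problem, $u\ge cb$ in $B_{s/2}$ if $C_1$ is large. By Hopf's lemma, $u\ge cby/s$ in $B^+_{5s}$. In $D=\{s/4<|x|<4s,\ 0<y<s/4\}$, consider
\[
P_a=\frac{\eps b\sqrt s}{|x|}\,U(a-|x|,y),\qquad0\le a\le3s .
\]
We have $\Delta P_a=\eps b\sqrt s\,(|x|^{-2}\partial_sU+|x|^{-3}U)\ge0$. The factor in front of $U$ is at least $1$ if $\eps C_1\ge4$, so $P_a$ is a subsolution.

Moreover $P_a\le C\eps b$ in $D$, and $P_a\le C\eps by/s$ on $\{|x|=4s\}$. So, for a small fixed $\eps$, $P_a<u$ on $\partial D\cap\{y>0\}$. Since $P_0$ has zero trace, $P_0\le u$. By Lemma~\ref{sweep}, $P_{3s}\le u$. As $U(s,0)\ge c\sqrt s$, the conclusion follows for large $C_1$.
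\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $x_0=0$. If $|u_A|\le M\sqrt A$, then $|u|\le M\sqrt A$ by the maximum principle for $u^\pm$, and Proposition~\ref{local} applies. So assume $0\le u_A\le\sigma A$, which gives $0\le u\le\sigma A$.

If $u(x_1,0)$ exceeds a large constant, then $u\ge1$ on $B_1^n(x_1)$ by Harnack's inequality. For such $x_1$, iterating Lemma~\ref{grow} at dyadic radii shows that
\begin{equation}\label{spread}
\sup_{B_{s/2}(x_1)}u\ge C_1\sqrt s\ \text{ for }1\le s\le A/8\quad\Longrightarrow\quad u\ge c_1u(x_1,0)\ \text{ on }B^n_{A/8}(x_1).
\end{equation}
Let $R=A/8$. Let $h$ be the harmonic function in $B_R^+$ that equals $u$ on the curved boundary and $0$ on the flat one, and let $\tau=\partial_yh(0)>0$. By boundary estimates for positive harmonic functions,
\begin{equation}\label{hh}
|h-\tau y|\le C\tau y|z|/A\ \text{ in }B^+_{R/2},\qquad u\ge c\tau y\ \text{ in }B^+_{A/2}.
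\end{equation}

\textbf{Step 1.} We show that $\tau\le\sigma+o(1)$ as $A\to\infty$, and that
\begin{equation}\label{rem}
0\le u-h\le C\min\{\sqrt A,1/\tau\}\qquad\text{in }B_R^+ .
\end{equation}

The hypothesis of \eqref{spread} holds if $u(x_1,0)\ge C\sqrt A$. Since $u(0)=0$, a chain of balls gives $u\le C_L\sqrt A$ on $B^n_{LA}$ for every $L$. The harmonic function $u-\sigma y$ is nonpositive on $\{y=A\}$. So it is at most $C_L\sqrt A+CA/L$ in $B_R^+$, and so is $h-\sigma y$. This proves the bound on $\tau$.

If $|x_1|<R$ and $u(x_1,0)\ge C/\tau$ with $C$ large, then \eqref{hh} gives
\[
\sup_{B_{s/2}(x_1)}u\ge\max\{C/\tau,\,c\tau s/2\}\ge C_1\sqrt s\qquad\text{for }1\le s\le A/8 .
\]
By \eqref{spread} we would have $u(0)>0$. So $u\le C\min\{\sqrt A,1/\tau\}$ on $B_R^n$, and \eqref{rem} follows.

\textbf{Step 2.} We reduce to an entire limit.

If $\tau\sqrt A\le C$, then $u\le C\sqrt A$ in $B_{R/2}$ by \eqref{hh} and \eqref{rem}, and Proposition~\ref{local} concludes the proof. It remains to exclude a sequence with $A_k\to\infty$ and $\tau_k\sqrt{A_k}\to\infty$.

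Let $r_k=\tau_k^{-2}$. Then $r_k/A_k\to0$, and we may assume that $r_k\to r_\infty\in[\sigma^{-2},\infty]$. By \eqref{hh}, \eqref{rem}, and Proposition~\ref{holder}, a subsequence of $(u_k)_{0,r_k}$ converges locally uniformly to $v=|y|+v_1$, with $0\le v_1\le C$ and $v_1(0)=0$. Since $v$ is subharmonic, $\Delta v_1\ge-2\mathcal H^2|_{\R^2}$. Testing with $\zeta^2v_1$ gives $\int_{B_r}|\nabla v_1|^2\le Cr^2$ for $r\ge1$. By Lemma~\ref{oned}(a), after a rotation $v_1=v_1(x_n,y)$ is nondecreasing in $x_n$.

\textbf{Step 3.} We conclude.

The trace of $v$ is not identically zero. If $r_\infty=\infty$, this follows from (ii) in Proposition~\ref{local}, applied to $u_k$ in $B_{r_k}$. If $r_\infty<\infty$, a zero trace would give $v_1\equiv0$. Then $u_k\to\tau y$ with $\tau\le\sigma<f(0)$, and \eqref{closed} would contradict $0\in\partial K_{u_k}$.

So the trace is positive exactly on a half-line $\{x_n>a\}$. There $\partial_yv_1=f_{r_\infty}(v)-1$, with the convention $f_\infty=0$, and this is a nonincreasing function of $x_n$. Since $v_1$ is bounded, smooth averages of $\partial_yv_1$ over long intervals tend to zero. Therefore $\partial_yv_1\ge0$ on the half-line. Thus $v_1$ is subharmonic where it is positive, and hence in the whole $(x_n,y)$-plane. Being bounded, it is constant. So $v_1\equiv v_1(0)=0$, a contradiction.
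\end{proof}

\end{document}
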